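\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\begin{document}

\begin{center}
{\textbf{{\Large A domain-independent gap in Friedlander's inequality}}}\\[5mm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that Friedlander's inequality $\mu_{k+1}\leq\lambda_{k}$ between the
Neumann and Dirichlet eigenvalues of the Laplacian holds with a margin that
does not depend on the domain. For every open set of finite measure in
$\mathbb{R}^{d}$, $d\geq2$, and every $k\geq1$ we prove that
$\mu_{k+1}\leq(1-c_{d}k^{-\beta})\lambda_{k}$, where $\beta=2/d+4/(d+1)$.
Hence the supremum of $\mu_{k+1}/\lambda_{k}$ over all such sets is less than
one for each $k$. The exponent cannot be taken smaller than $1/d$. The estimate
also yields Friedlander's inequality for media with measurable, nearly constant
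coefficients.
\end{abstract}

\section*{Introduction}

The comparison of the frequencies of a free and a fixed membrane is a classical
subject of spectral geometry. Let $0=\mu_{1}\leq\mu_{2}\leq\dots$ and
$\lambda_{1}\leq\lambda_{2}\leq\dots$ be the Neumann and Dirichlet eigenvalues
of the Laplacian in a region $\Omega\subset\mathbb{R}^{d}$. The variational
principle gives $\mu_{k}\leq\lambda_{k}$. Friedlander \cite{Fr} proved the
stronger inequality $\mu_{k+1}\leq\lambda_{k}$, conjectured by Payne. On an
interval it is an equality, whereas for $d\geq2$ it is strict, as was shown by
Filonov \cite{Fil}.

Most improvements of this inequality increase the index on its left-hand side;
see \cite{Payne,LW} for convex domains and \cite{Roh,FG,Fil2} for recent work.
We are concerned with the size of the gap between the two eigenvalues, that is,
with the best constant
\[
r_{k}=\sup_{\Omega}\frac{\mu_{k+1}(\Omega)}{\lambda_{k}(\Omega)}.
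\]
A shift of the index does not by itself bound this ratio away from one, since
eigenvalues may be multiple or clustered. Neither does the strict inequality,
since a maximizing sequence of domains may degenerate. For the first two
indices the answer comes from isoperimetric inequalities. Among regular sets of
a given volume, the ball maximizes $\mu_{2}$ and minimizes $\lambda_{1}$ (see
\cite{Hen}). A pair of equal balls minimizes $\lambda_{2}$ and, by a theorem of
Bucur and Henrot \cite{BH}, maximizes $\mu_{3}$. For larger $k$ the extremal
sets are unknown, and the general volume bounds of Kr\"{o}ger \cite{Kr} and of
Li and Yau \cite{LY} combine to a constant greater than one. To our knowledge,
it has not been known whether $r_{k}<1$ for all $k$.

In this paper we answer this question affirmatively in every dimension
$d\geq2$. More precisely, we prove that
\begin{equation}
c_{d}\,k^{-\beta}\leq1-r_{k}\leq2\sqrt{d}\,k^{-1/d},\qquad
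\beta=\frac{2}{d}+\frac{4}{d+1}<\frac{6}{d}, \label{twosided}
\end{equation}
with $c_{d}>0$. The sets are not assumed to be bounded, connected or regular.
The two exponents in (\ref{twosided}) do not match, and we do not determine the
exact order of $1-r_{k}$.

As in \cite{Fil}, our trial space consists of Dirichlet eigenfunctions and one
solution of the Helmholtz equation. The Fourier transform of the indicator
function of $\Omega$ was brought into this argument by Benguria, Levitin and
Parnovski \cite{BLP}, who used its zeros. We use its $L^{2}$ mass to find a
spherical wave whose Rayleigh quotient lies below $\lambda_{k}$ by a definite
amount. We then show that no function vanishing on the boundary can be too
close to satisfying the Neumann eigenvalue equation.

The main estimate is stated in Section~\ref{statement} and proved in
Section~\ref{derivation}. Section~\ref{cases} contains special cases and the
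upper bound in (\ref{twosided}). Inhomogeneous media are treated in
Section~\ref{media}.

\section{Statement of the problem\label{statement}}

Let $\Omega\subset\mathbb{R}^{d}$, $d\geq2$, be a non-empty open set of finite
measure $V$, and let $\chi$ be its indicator function. We write $\Vert
\cdot\Vert$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product
of the complex space $L^{2}(\Omega)$, and put $\Vert u\Vert_{H^{1}}^{2}
=\Vert\nabla u\Vert^{2}+\Vert u\Vert^{2}$. The eigenvalues are defined by
\[
\lambda_{j}=\inf_{\substack{L\subset H_{0}^{1}(\Omega)\\ \dim L=j}}\;
\sup_{u\in L\setminus\{0\}}\frac{\Vert\nabla u\Vert^{2}}{\Vert u\Vert^{2}},
\qquad
\mu_{j}=\inf_{\substack{L\subset H^{1}(\Omega)\\ \dim L=j}}\;
\sup_{u\in L\setminus\{0\}}\frac{\Vert\nabla u\Vert^{2}}{\Vert u\Vert^{2}}.
\]
Since $V<\infty$, the Dirichlet spectrum is discrete and positive; we denote
orthonormal Dirichlet eigenfunctions by $u_{1},u_{2},\dots$. The numbers
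$\mu_{j}$ are the Neumann eigenvalues whenever the Neumann spectrum is
discrete, but its discreteness will not be needed.

Our main result is that \emph{there is a constant $c_{d}>0$, depending only on
$d$, such that for every such set $\Omega$ and every $k\geq1$}
\begin{equation}
\mu_{k+1}\leq\left(1-c_{d}\,k^{-\beta}\right)\lambda_{k},\qquad
\beta=\frac{2}{d}+\frac{4}{d+1}. \label{main}
\end{equation}

Below, $c$ and $C$ are positive constants that depend only on $d$ and may
change from line to line. The ball of radius $r$ about the origin is denoted by
$B_{r}$, and $\sigma$ is the surface measure on $\mathbb{S}^{d-1}$ of total
mass one. The Fourier transform is $\hat{g}(\xi)=\int g(x)e^{-ix\cdot\xi}dx$.
Functions in $H_{0}^{1}(\Omega)$ are extended by zero; they then belong to
$H^{1}(\mathbb{R}^{d})$ and have the same norm.

\section{Derivation of the estimate\label{derivation}}

Inequality (\ref{main}) is invariant under dilations, so we may assume that
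$\lambda_{k}=1$. Suppose that
\begin{equation}
\mu_{k+1}>1-\delta\qquad\text{for some }\delta\in(0,1/2]. \label{assume}
\end{equation}
We will deduce that $\delta\geq ck^{-\beta}$.

The Neumann Laplacian is the self-adjoint operator associated with the form
$\Vert\nabla u\Vert^{2}$ on $H^{1}(\Omega)$. Let $\Pi$ be its spectral
projection for the interval $[0,1-\delta]$. By (\ref{assume}), the rank of
$\Pi$ is at most $k$. By the spectral theorem, for every $h\in H^{1}(\Omega)$
the function $h^{\prime}=h-\Pi h$ satisfies
\begin{equation}
(1-\delta)\Vert h^{\prime}\Vert^{2}\leq\Vert\nabla h^{\prime}\Vert^{2}
\leq\Vert\nabla h\Vert^{2}. \label{spectral}
\end{equation}

\subsection{The volume and the indicator function}

We first bound the volume by Kr\"{o}ger's argument \cite{Kr}. Apply
(\ref{spectral}) to $e_{\xi}(x)=e^{ix\cdot\xi}$ with $|\xi|\leq1/2$. Since
$\Vert e_{\xi}\Vert^{2}=V$ and $\Vert\nabla e_{\xi}\Vert^{2}\leq V/4$, we get
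$\Vert e_{\xi}-\Pi e_{\xi}\Vert^{2}\leq V/2$, and thus $\Vert\Pi e_{\xi}
\Vert^{2}\geq V/2$. Plancherel's theorem, applied to an orthonormal basis of
the range of $\Pi$, shows that $\int_{\mathbb{R}^{d}}\Vert\Pi e_{\xi}\Vert
^{2}d\xi\leq(2\pi)^{d}k$. Therefore
\begin{equation}
V\leq Ck. \label{volume}
\end{equation}

Next we show that a fixed fraction of the $L^{2}$ mass of $\hat{\chi}$ lies in
the unit ball. For a bounded measurable set $A\subset\mathbb{R}^{d}$, let
$T_{A}$ be the operator on $L^{2}(\Omega)$ with kernel $(2\pi)^{-d}\int
_{A}e^{i(x-y)\cdot\xi}d\xi$. Its Hilbert--Schmidt norm is given by
\begin{equation}
\Vert T_{A}\Vert_{HS}^{2}=\frac{1}{(2\pi)^{2d}}\int\limits_{A}\int
\limits_{A}|\hat{\chi}(\xi-\xi^{\prime})|^{2}d\xi\,d\xi^{\prime}. \label{hs}
\end{equation}
For $j\leq k$ we have $\Vert\nabla u_{j}\Vert\leq1$, so that
\[
\langle T_{B_{2}}u_{j},u_{j}\rangle=1-\frac{1}{(2\pi)^{d}}\int\limits_{|\xi
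|\geq2}|\hat{u}_{j}(\xi)|^{2}d\xi\geq\frac{3}{4}.
\]
It follows that $\Vert T_{B_{2}}\Vert_{HS}\geq\frac{3}{4}\sqrt{k}$. Split
$B_{2}$ into $N=N(d)$ disjoint measurable sets of diameter less than one. By
the triangle inequality, one of these sets $A$ satisfies $\Vert T_{A}\Vert
_{HS}\geq3\sqrt{k}/(4N)$. Now (\ref{hs}) and (\ref{volume}) give
\[
\int\limits_{B_{1}}|\hat{\chi}(\eta)|^{2}d\eta\geq ck\geq c_{1}V
\]
with $c_{1}=c_{1}(d)>0$.

This mass cannot all sit close to the origin. Define $a>0$ by $|B_{1}
|a^{d}=c_{1}/2$. Since $|\hat{\chi}|\leq V$, the set $|\eta|\leq aV^{-1/d}$
contributes at most $c_{1}V/2$ to the last integral. Hence
\begin{equation}
\int\limits_{B_{1}}|\eta|\,|\hat{\chi}(\eta)|^{2}d\eta\geq\frac{ac_{1}}
{2}\,V^{1-1/d}. \label{moment}
\end{equation}

\subsection{A spherical wave with a small Rayleigh quotient}

Consider the Hermitian form
\[
Q(u,h)=\int\limits_{\Omega}\left(\nabla u\cdot\nabla\overline{h}
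-u\overline{h}\right)dx,\qquad u,h\in H^{1}(\Omega),
\]
and the standing spherical waves
\[
J_{y}(x)=\int\limits_{\mathbb{S}^{d-1}}e^{i(x-y)\cdot\omega}d\sigma(\omega).
\]
Each $J_{y}$ solves the Helmholtz equation $\Delta J_{y}+J_{y}=0$ in
$\mathbb{R}^{d}$. It is bounded together with its gradient, and so belongs to
$H^{1}(\Omega)$. Substitution into the form gives
\[
Q(J_{y},J_{y})=\iint(\omega\cdot\omega^{\prime}-1)\,\overline{\hat{\chi}
(\omega-\omega^{\prime})}\,e^{-iy\cdot(\omega-\omega^{\prime})}d\sigma
(\omega)\,d\sigma(\omega^{\prime}).
\]
This expression can have either sign. However, its integral over all centers
$y\in\Omega$ is negative, because $1-\omega\cdot\omega^{\prime}=|\omega
-\omega^{\prime}|^{2}/2$:
\begin{equation}
\int\limits_{\Omega}Q(J_{y},J_{y})\,dy=-\frac{1}{2}\iint|\omega-\omega
^{\prime}|^{2}\,|\hat{\chi}(\omega-\omega^{\prime})|^{2}d\sigma(\omega
)\,d\sigma(\omega^{\prime}). \label{average}
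\end{equation}

To estimate the right-hand side we need the distribution of $\eta
=\omega-\omega^{\prime}$ under $\sigma\times\sigma$. This distribution is
rotation invariant, and $t=\omega\cdot\omega^{\prime}=1-|\eta|^{2}/2$ has a
density proportional to $(1-t^{2})^{(d-3)/2}$ on $(-1,1)$. (Here the assumption
$d\geq2$ is used.) Consequently, $\eta$ has a density proportional to
\[
|\eta|^{-1}(4-|\eta|^{2})^{(d-3)/2},\qquad|\eta|<2.
\]
In $B_{1}$ this density is at least $c|\eta|^{-1}$. From (\ref{average}) and
(\ref{moment}) we obtain
\[
\int\limits_{\Omega}Q(J_{y},J_{y})\,dy\leq-cV^{1-1/d},
\]
and so there is a point $y\in\Omega$ with $Q(J_{y},J_{y})\leq-cV^{-1/d}$.

The standard estimate for Bessel functions gives $|J_{y}(x)|^{2}\leq
C|x-y|^{1-d}$. Integrating separately over $|x-y|<V^{1/d}$ and over the rest of
$\Omega$, we find that $\Vert J_{y}\Vert^{2}\leq CV^{1/d}$. Put $w=J_{y}/\Vert
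J_{y}\Vert$ and $b=-Q(w,w)=1-\Vert\nabla w\Vert^{2}$. In view of
(\ref{volume}),
\begin{equation}
ck^{-2/d}\leq b\leq1,\qquad\Vert w\Vert=1,\qquad\Vert w\Vert_{H^{1}}\leq
\sqrt{2}. \label{wave}
\end{equation}

\subsection{An approximate Neumann eigenfunction}

Since $w$ solves the Helmholtz equation, $Q(w,\varphi)=0$ for all $\varphi\in
H_{0}^{1}(\Omega)$. As $Q(w,w)\neq0$, this implies that $w\notin H_{0}
^{1}(\Omega)$. Thus $u_{1},\dots,u_{k},w$ span a space of dimension $k+1$. The
rank of $\Pi$ is at most $k$, so this space contains a function
\[
v=\varphi+\alpha w,\qquad\varphi\in\mathrm{span}\{u_{1},\dots,u_{k}
\},\quad\alpha\in\mathbb{C},
\]
with $\Vert v\Vert=1$ and $\Pi v=0$. We have $Q(\varphi,\varphi)\leq0$, because
$\lambda_{k}=1$. Together with (\ref{spectral}) this yields
\begin{equation}
-\delta\leq Q(v,v)=Q(\varphi,\varphi)-b|\alpha|^{2}\leq-b|\alpha|^{2}\leq0.
\label{squeeze}
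\end{equation}
In particular,
\begin{equation}
|\alpha|\leq\tau,\qquad\text{where }\tau=\sqrt{\delta/b}\geq\sqrt{\delta}.
\label{alpha}
\end{equation}

Inequalities (\ref{squeeze}) also force $v$ to satisfy the weak Neumann
equation up to a small error. Indeed, by (\ref{spectral}) the form $Q_{\delta
}(u,h)=Q(u,h)+\delta\langle u,h\rangle$ is non-negative on $H^{1}(\Omega
)\cap\ker\Pi$, and by (\ref{squeeze}) we have $Q_{\delta}(v,v)\leq\delta$. Let
$h\in H^{1}(\Omega)$ and $h^{\prime}=h-\Pi h$. Since $\Pi$ is a spectral
projection and $\Pi v=0$, we have $Q_{\delta}(v,h)=Q_{\delta}(v,h^{\prime})$.
Moreover, $Q_{\delta}(h^{\prime},h^{\prime})\leq\Vert\nabla h^{\prime}\Vert
^{2}\leq\Vert\nabla h\Vert^{2}$. The Cauchy--Schwarz inequality for $Q_{\delta
}$ now gives
\[
|Q(v,h)|\leq\sqrt{\delta}\,\Vert\nabla h\Vert+\delta\Vert h\Vert\leq
2\sqrt{\delta}\,\Vert h\Vert_{H^{1}}.
\]
By (\ref{wave}) and (\ref{alpha}), $|Q(\alpha w,h)|\leq\sqrt{2}\,\tau\Vert
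h\Vert_{H^{1}}$. Therefore
\begin{equation}
|Q(\varphi,h)|\leq4\tau\Vert h\Vert_{H^{1}}\qquad\text{for all }h\in
H^{1}(\Omega). \label{quasi}
\end{equation}

The function $\varphi$ satisfies the Dirichlet condition exactly and, by
(\ref{quasi}), the Neumann condition approximately. Its extension by zero is
then an approximate solution of the Helmholtz equation in the whole space. To
make this precise, define $h\in H^{1}(\mathbb{R}^{d})$ by
\[
\hat{h}(\xi)=\frac{|\xi|^{2}-1}{|\xi|^{2}+1}\,\hat{\varphi}(\xi).
\]
Both $\varphi$ and $\nabla\varphi$ vanish almost everywhere outside $\Omega$.
Hence Plancherel's theorem gives
\[
Q(\varphi,h|_{\Omega})=\frac{1}{(2\pi)^{d}}\int\limits_{\mathbb{R}^{d}}
\frac{(|\xi|^{2}-1)^{2}}{|\xi|^{2}+1}\,|\hat{\varphi}(\xi)|^{2}d\xi=\Vert
h\Vert_{H^{1}(\mathbb{R}^{d})}^{2}.
\]
Comparing this with (\ref{quasi}) we see that $\Vert h\Vert_{H^{1}
(\mathbb{R}^{d})}\leq4\tau$. Since $(r^{2}-1)^{2}/(r^{2}+1)\geq(r-1)^{2}$ for
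$r\geq0$, it follows that
\begin{equation}
\frac{1}{(2\pi)^{d}}\int\limits_{\mathbb{R}^{d}}(|\xi|-1)^{2}\,|\hat{\varphi
}(\xi)|^{2}d\xi\leq16\tau^{2}. \label{shell}
\end{equation}

On the other hand, the Fourier transform of a function that lives on a set of
finite measure cannot be concentrated too close to a sphere. Namely, every
$g\in L^{2}(\mathbb{R}^{d})$ that vanishes outside a set of measure $V$
satisfies
\begin{equation}
\Vert g\Vert_{L^{2}(\mathbb{R}^{d})}^{2}\leq C(1+V)^{4/(d+1)}\int
\limits_{\mathbb{R}^{d}}(|\xi|-1)^{2}\,|\hat{g}(\xi)|^{2}d\xi. \label{uncert}
\end{equation}
This inequality is verified in the Appendix. By (\ref{volume}), (\ref{shell})
and (\ref{uncert}) we have $\Vert\varphi\Vert\leq Ck^{2/(d+1)}\tau$, and thus
\[
1=\Vert v\Vert\leq\Vert\varphi\Vert+|\alpha|\leq Ck^{2/(d+1)}\tau.
\]
Recalling (\ref{wave}) and the definition of $\tau$, we conclude that
\[
\delta=b\tau^{2}\geq c_{2}\,k^{-2/d}\,k^{-4/(d+1)}=c_{2}\,k^{-\beta}
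\]
with $c_{2}=c_{2}(d)>0$.

Finally, set $c_{d}=\frac{1}{2}\min(c_{2},1)$. The number $\delta
=c_{d}k^{-\beta}$ lies in $(0,1/2]$ and violates the last inequality. Hence
(\ref{assume}) is false for this $\delta$, which proves (\ref{main}).

\section{Special cases\label{cases}}

\subsection{Two and three dimensions}

For a planar membrane and for an acoustic cavity, estimate (\ref{main}) reads
\begin{align*}
\mu_{k+1}  &  \leq\left(1-ck^{-7/3}\right)\lambda_{k},\qquad d=2,\\
\mu_{k+1}  &  \leq\left(1-ck^{-5/3}\right)\lambda_{k},\qquad d=3.
\end{align*}
It can also be written as a bound on the difference of the eigenvalues. The
Li--Yau inequality \cite{LY} implies that $\lambda_{k}\geq c(k/V)^{2/d}$, and
therefore
\[
\lambda_{k}-\mu_{k+1}\geq c\,V^{-2/d}\,k^{-4/(d+1)}.
\]
The right-hand side equals $cV^{-1}k^{-4/3}$ in the plane and $cV^{-2/3}k^{-1}$
in space.

\subsection{The cube}

The unit cube shows that the relative gap in (\ref{main}) has to decay with
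$k$. Its eigenvalues are the numbers $\pi^{2}|m|^{2}$, where the vector $m$ has
positive integer entries in the Dirichlet problem and non-negative integer
entries in the Neumann problem. Adding $(1,\dots,1)$ maps the second set of
vectors bijectively onto the first one, and increases $|m|$ by at most
$\sqrt{d}$. Consequently,
\[
\sqrt{\lambda_{k}}\leq\sqrt{\mu_{k}}+\pi\sqrt{d}\leq\sqrt{\mu_{k+1}}+\pi
\sqrt{d}.
\]
The entries of the vectors corresponding to $\lambda_{1},\dots,\lambda_{k}$ do
not exceed $\sqrt{\lambda_{k}}/\pi$, so $\sqrt{\lambda_{k}}\geq\pi k^{1/d}$.
Thus $\sqrt{\mu_{k+1}/\lambda_{k}}\geq1-\sqrt{d}\,k^{-1/d}$. Using $s^{2}
\geq2s-1$, we obtain
\[
\frac{\mu_{k+1}}{\lambda_{k}}\geq1-2\sqrt{d}\,k^{-1/d}.
\]
Together with (\ref{main}) this proves (\ref{twosided}). In particular,
$r_{k}\rightarrow1$ as $k\rightarrow\infty$, and (\ref{main}) is false with any
exponent smaller than $1/d$.

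\section{Friedlander's inequality in inhomogeneous media\label{media}}

Because the margin in (\ref{main}) is the same for all sets, the coefficients
of the operator can be perturbed by an amount that does not depend on the
shape. Let $A(x)$ be a measurable real symmetric matrix function and $\rho(x)$
a measurable function on $\Omega$, with
\[
(1+\varepsilon)^{-1}I\leq A(x)\leq(1+\varepsilon)I,\qquad(1+\varepsilon
)^{-1}\leq\rho(x)\leq1+\varepsilon.
\]
Denote by $\tilde{\lambda}_{j}$ and $\tilde{\mu}_{j}$ the Dirichlet and Neumann
min-max values of the equation $-\mathrm{div}(A\nabla u)=\lambda\rho u$. The
corresponding Rayleigh quotient differs from that of the Laplacian by a factor
between $(1+\varepsilon)^{-2}$ and $(1+\varepsilon)^{2}$. By (\ref{main}),
\[
\tilde{\mu}_{k+1}\leq(1+\varepsilon)^{4}\left(1-c_{d}k^{-\beta}\right)
\tilde{\lambda}_{k}.
\]
Since $(1+s/4)^{4}(1-s)\leq e^{s}(1-s)<1$ for $0<s<1$, we arrive at the
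following conclusion. If $K\geq1$ and $\varepsilon\leq c_{d}K^{-\beta}/4$, then
\[
\tilde{\mu}_{k+1}<\tilde{\lambda}_{k},\qquad1\leq k\leq K,
\]
on every open set of finite measure. No continuity of the coefficients is
required.

\section*{Appendix}

Here we derive (\ref{uncert}) from the Stein--Tomas restriction theorem
\cite{Tomas,Stein}. This theorem states that for $d\geq2$ and $p=2(d+1)/(d+3)$
\[
\int\limits_{\mathbb{S}^{d-1}}|\hat{g}(\omega)|^{2}d\sigma(\omega)\leq C\Vert
g\Vert_{L^{p}(\mathbb{R}^{d})}^{2},\qquad g\in L^{1}(\mathbb{R}^{d})\cap
L^{p}(\mathbb{R}^{d}).
\]
By scaling, the same bound holds with $\hat{g}(r\omega)$ in place of $\hat
{g}(\omega)$, uniformly in $1/2\leq r\leq3/2$.

Suppose that $g\in L^{2}(\mathbb{R}^{d})$ vanishes outside a set of measure
$V$. Then $g\in L^{1}(\mathbb{R}^{d})$, and H\"{o}lder's inequality gives
\[
\Vert g\Vert_{L^{p}(\mathbb{R}^{d})}^{2}\leq V^{2/p-1}\Vert g\Vert
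_{L^{2}(\mathbb{R}^{d})}^{2}=V^{2/(d+1)}\Vert g\Vert_{L^{2}(\mathbb{R}^{d}
)}^{2}.
\]
Integrating in $r$, we find a constant $C_{0}=C_{0}(d)\geq1$ such that for
$0<s\leq1/2$
\[
\frac{1}{(2\pi)^{d}}\int\limits_{||\xi|-1|\leq s}|\hat{g}(\xi)|^{2}d\xi\leq
C_{0}\,s\,(1+V)^{2/(d+1)}\Vert g\Vert_{L^{2}(\mathbb{R}^{d})}^{2}.
\]
Choose $s=(2C_{0})^{-1}(1+V)^{-2/(d+1)}$. By Plancherel's theorem, at least
half of the $L^{2}$ mass of $\hat{g}$ then lies in the region $||\xi|-1|>s$.
Therefore
\[
\frac{1}{(2\pi)^{d}}\int\limits_{\mathbb{R}^{d}}(|\xi|-1)^{2}\,|\hat{g}
(\xi)|^{2}d\xi\geq\frac{s^{2}}{2}\,\Vert g\Vert_{L^{2}(\mathbb{R}^{d})}^{2},
\]
which is (\ref{uncert}).

\end{document}
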